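\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newenvironment{proof}{\removelastskip\par\medskip\noindent{\em proof} \rm}{\penalty-20\null\hfill$\square$\par\medbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\fr}{\hfill$\blacksquare$}

\title{The Hardy space endpoint along the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cancellation that a smooth atom needs in order for the Hilbert transform and the maximal function along $(t,t^2,\ldots,t^d)$, $d\geq3$, to map sums of its translates and dilates into weak $L^1$: its integral in the last two variables must vanish. We deduce that neither operator maps $H^1$ into $L^{1,\infty}$, so that Christ's theorem for the parabola does not extend to higher dimensions, and that the averages of an $H^1$ function along the curve can diverge almost everywhere.
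\end{abstract}

\tableofcontents

\section{Introduction}

A well known theorem of Christ \cite{Christ88} describes the behavior at $p=1$ of the basic operators associated with the parabola. To recall it, let $\gamma(t):=(t,t^2,\ldots,t^d)$, fix a non-negative $\chi_0\in C^\infty_c(0,\infty)$ which is positive on $[1,2]$ and put
\[
\cH f(x):={\rm p.v.}\int_\R f(x-\gamma(t))\,\frac{\d t}t,\qquad
\cM f(x):=\sup_{k\in\Z}\Big|\int f(x-\gamma(2^kt))\chi_0(t)\,\d t\Big|.
\]
Then for $d=2$ it holds
\begin{equation}
\label{eq:christ}
\|\cH f\|_{L^{1,\infty}}+\|\cM f\|_{L^{1,\infty}}\leq C\|f\|_{H^1},
\end{equation}
where $H^1$ is the Hardy space built on the dilations which preserve the curve. Roughly speaking, the effect of an atom at the scales below a suitable threshold is confined to a set of small measure, while at the remaining scales the vanishing of its mean gives an estimate in $L^2$.

Both operators are bounded on $L^p$, $1<p<\infty$, in every dimension \cite{SteinWainger78}, and much work has been devoted to what happens near $L^1$. We refer to \cite{ChristStein87} for bounds on $L\log L$, to \cite{SeegerTao01} for the product Hardy space in the plane and to \cite{STW04} for bounds on $L\log\log L$ in the case of hypersurfaces. For lacunary maximal functions generated by isotropic dilations, estimates like \eqref{eq:christ} are known for the sphere \cite{Christ88} and for wider classes of measures \cite{Oberlin96}, \cite{Heo01}, \cite{SeegerWright11}, while hypersurfaces under non-isotropic dilations have been treated by LaVictoire. In the negative direction, Zhou \cite{Zhou26} has recently built an absolutely continuous measure with polynomial Fourier decay for which the Hardy space estimate fails, and Lai and Liu \cite{LaiLiu26} have shown that the lacunary spherical maximal function is not of weak type $(1,1)$. The latter result, compared with \cite{Christ88}, also shows that the endpoint problems on $L^1$ and on $H^1$ can have different answers. To our knowledge, the validity of \eqref{eq:christ} for $d\geq3$ has remained open, already for the curve $(t,t^2,t^3)$.

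Our main goal is to identify the cancellation that \eqref{eq:christ} really requires. Given a Schwartz function $\phi$ on $\R^d$, $d\geq3$, we prove in Theorem \ref{thm:main} that $\cH$ and $\cM$ satisfy the weak type bound on superpositions of translates and dilates of $\phi$ if and only if
\begin{equation}
\label{eq:cancel}
\int_{\R^2}\phi(x_1,\ldots,x_d)\,\d x_{d-1}\,\d x_d=0,\qquad\forall (x_1,\ldots,x_{d-2})\in\R^{d-2}.
\end{equation}
In the plane \eqref{eq:cancel} just says that $\phi$ has mean zero, whereas for $d\geq3$ it is much stronger. The special role of the last two variables has a simple explanation. For large $t$ the curve is almost parallel to the $x_d$-axis, its slope being of order $t^{-1}$ in the variable $x_{d-1}$ and at most of order $t^{-2}$ in the previous ones. Hence there are long arcs which explore a large portion of the $(x_{d-1},x_d)$-plane while $x_1,\ldots,x_{d-2}$ stay almost frozen, and along such arcs the oscillations in these variables go unnoticed.

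\bigskip

It follows that \eqref{eq:christ} is false for every $d\geq3$ and for each of the two operators, see Theorem \ref{thm:hardy}. We also obtain a function in $H^1$ whose averages over shrinking arcs of the curve diverge almost everywhere, and we locate the frequencies responsible for the failure, see Theorems \ref{thm:div} and \ref{thm:spec}.

The necessity of \eqref{eq:cancel} relies on an explicit planar set whose projections have prescribed sizes. It comes from the digit formula for Besicovitch sets, for which see \cite{Sawyer87} and \cite{Keich99}, used with unevenly spaced slopes, and we estimate it with the $L^2$ count of C\'ordoba \cite{Cordoba77}. Sets with prescribed projections go back to Davies and Falconer \cite{Falconer86}. The idea of matching the size of the projections with the scale of the averages, and of getting a large level set from a support bound and an $L^2$ bound, appears in \cite{LaiLiu26}, where a random construction is used. The proof of sufficiency adapts the stopping time scheme of \cite{Christ88}, which in turn builds on \cite{Fefferman70}.

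\section{The cancellation criterion}

\subsection{Preliminary notions}

From now on $d\geq 3$. Points of $\R^d$ are written as $x=(z,y)$ with $z\in\R^{d-2}$ and $y=(u,v)\in\R^2$. We denote by $|E|$ the Lebesgue measure of $E$ and put $\|F\|_{1,\infty}:=\sup_{\lambda>0}\lambda|\{|F|>\lambda\}|$. By \emph{measure} we always mean a compactly supported complex Borel measure $\nu$, whose total variation is denoted by $\|\nu\|$. Thus $\phi*\nu$ is a Schwartz function whenever $\phi$ is.

For $j\in\Z$ we let $\delta_jx:=(2^jx_1,2^{2j}x_2,\ldots,2^{dj}x_d)$, so that $\delta_j\gamma(t)=\gamma(2^jt)$ and $\det\delta_j=2^{jQ}$ with $Q:=d(d+1)/2$. Given a Schwartz function $\phi$ we put
\[
\phi_j:=2^{-jQ}\,\phi\circ\delta_{-j},\qquad\qquad\psi(z):=\int_{\R^2}\phi(z,y)\,\d y,
\]
so that \eqref{eq:cancel} reads $\psi\equiv0$.

To any $\chi\in C^\infty_c(\R\setminus\{0\})$ we associate the measures $\sigma_k=\sigma^\chi_k$, $k\in\Z$, defined by
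\[
\sigma_k*f(x):=\int f(x-\gamma(2^kt))\chi(t)\,\d t .
\]
Pick an even $\beta\in C^\infty_c(\R\setminus\{0\})$ with $\sum_k\beta(2^{-k}t)=1$ for $t\neq0$ and put $\chi_1(t):=\beta(t)/t$. Then $\int\chi_1=0$ and for every Schwartz function $f$ we have, pointwise,
\[
\cM f=\sup_k|\sigma^{\chi_0}_k*f|,\qquad\qquad\cH f=\sum_k\sigma^{\chi_1}_k*f .
\]
The positive constants $c,C$ may change from line to line. They depend only on $d$, on $\phi$ and on the various cut-off functions, which are fixed once and for all.

\subsection{A planar set with prescribed projections}

Here we build the configuration that will be placed in the plane $\{z=0\}$. For $j\geq1$ put
\[
\theta_j:=j^{-\frac1{d-1}},\qquad\qquad\alpha_j:=\theta_j-\theta_{j+1},
\]
and notice that $(\alpha_j)$ is decreasing, $\alpha_j\leq\theta_j^d$ and $\theta_j\leq2\theta_{j+1}$. For a positive integer $n$ define
\[
P_n:=\Big\{\sum_{j=1}^n\eps_j\,2^{n-j}(\theta_j,1)\ :\ \eps_1,\ldots,\eps_n\in\{0,1\}\Big\}\subset\R^2 .
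\]
We call $\eps_1,\ldots,\eps_n$ the \emph{digits} of the point $p=(u_p,v_p)\in P_n$. They are the binary digits of $v_p$, which takes each of the values $0,1,\ldots,2^n-1$ exactly once. Since $0\leq \theta_j-\theta_i\leq(i-j)\alpha_j$ for $i>j$, we have
\begin{equation}
\label{eq:tail}
\sum_{i>j}2^{n-i}(\theta_j-\theta_i)\leq2\alpha_j2^{n-j}.
\end{equation}
Fix a non-negative $\omega\in C^\infty_c((-\frac14,\frac14)^2)$ with integral 1 and put
\[
g:=\sum_{p\in P_n}\omega(\cdot-p),\qquad\qquad\rho_s(u):=\int_\R g(u+sv,v)\,\d v,\quad s\in(0,1].
\]
The summands in $g$ have disjoint supports, hence
\begin{equation}
\label{eq:g}
|g|+|\nabla g|\leq C,\qquad\int g=2^n,\qquad\supp g\subset\{|v|\leq2^n\}.
\end{equation}

\begin{proposition}\label{prop:plane}
There is $\kappa>0$ such that for every $n$ large enough the sets $E_s:=\{u\in\R:\rho_s(u)\geq\kappa s^{-d}\}$ satisfy
\begin{equation}
\label{eq:plane}
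\int_{1/n}^1|E_s|\,s^{-d-1}\,\d s\geq c\,2^n\log n .
\end{equation}
\end{proposition}
\begin{proof}
Put $\pi_s(u,v):=u-sv$ and $s_n:=\theta_{\lfloor n/2\rfloor}\geq1/n$. The contribution of $p\in P_n$ to $\rho_s$ is bounded by $C$, has integral 1 and is supported in the interval of length 1 centered at $\pi_s(p)$. We claim that
\begin{equation}
\label{eq:supp}
|\supp\rho_s|\leq C2^ns^d,\qquad\forall s\in[s_n,1].
\end{equation}
Indeed, find $j\leq n/2$ with $\theta_{j+1}\leq s\leq\theta_j$. For $i>j$ we have $0\leq s-\theta_i\leq\theta_j-\theta_i$, so by \eqref{eq:tail} the points sharing the first $j$ digits are sent by $\pi_s$ into an interval of length $2\alpha_j2^{n-j}$. Therefore
\[
|\supp\rho_s|\leq2^j(2\alpha_j2^{n-j}+1)\leq2^{n+1}(2s)^d+2^{n/2},
\]
and \eqref{eq:supp} follows because $s\geq1/n$.

Our second claim is
\begin{equation}
\label{eq:energy}
\int_a^{2a}\!\int_\R\rho_s^2(u)\,\d u\,\d s\leq C2^na^{1-d},\qquad\forall a\in(0,\tfrac12].
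\end{equation}
The left hand side is at most $C\sum_{p,q\in P_n}\ell(p,q)$, where, writing $w:=|v_p-v_q|$,
\[
\ell(p,q):=\big|\{s\in[a,2a]\ :\ |\pi_s(p-q)|\leq1\}\big|\leq\min\{a,2/w\}.
\]
The pairs with $w\leq4/a$ are at most $2^n(1+8/a)$ and contribute at most $9\cdot2^n$ to the sum. We sort the other ones according to the position $j$ of the first digit where $p$ and $q$ differ. There are $2^{j-1}$ choices for the common digits, and once these are fixed $v_p$ and $v_q$ lie in opposite halves of a given block of $2^{n-j+1}$ consecutive integers. Thus $w\leq2^{n-j+1}$ and at most $2^jw$ ordered pairs correspond to given $j$ and $w$. Consequently, for every $W>0$
\begin{equation}
\label{eq:count}
\text{the pairs with given $j$ and $w\leq W$ contribute at most $2^{j+1}W$.}
\end{equation}
The indices $j$ with $\theta_j>a/2$ are at most $(2/a)^{d-1}$, and by \eqref{eq:count} each of them contributes at most $2^{n+2}$. If instead $\theta_j\leq a/2$, denoting by $\eps_i,\eps'_i$ the digits of $p,q$ we write
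\[
\pi_s(p-q)=(\theta_j-s)(v_p-v_q)+\sum_{i>j}(\eps_i-\eps'_i)2^{n-i}(\theta_i-\theta_j),
\]
so that \eqref{eq:tail} gives $|\pi_s(p-q)|\geq aw/2-2\alpha_j2^{n-j}$ for $s\geq a$. As $aw/4>1$, we can have $\ell(p,q)>0$ only if $w\leq8\alpha_j2^{n-j}/a$. By \eqref{eq:count} all these indices together contribute at most
\[
\frac{2^{n+4}}a\sum_{j\,:\,\theta_j\leq a/2}\alpha_j\leq2^{n+3},
\]
and \eqref{eq:energy} is proved.

Now let $[a,2a]\subset[s_n,1]$. Since $\int\rho_s=2^n$, the bound \eqref{eq:supp} shows that $\int_{E_s}\rho_s\geq2^{n-1}$ provided $\kappa$ is a small enough constant. The Cauchy-Schwarz inequality and \eqref{eq:energy} then yield
\[
(2^{n-1}a)^2\leq C2^na^{1-d}\int_a^{2a}|E_s|\,\d s,
\]
whence $\int_a^{2a}|E_s|s^{-d-1}\,\d s\geq c2^n$. We conclude observing that $[s_n,1]$ contains at least $c\log n$ intervals of the form $[a,2a]$ with disjoint interiors.
\end{proof}

\subsection{A decomposition at a single scale}

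The sufficiency of \eqref{eq:cancel} will come from the next statement. The weights $w_k$ in it record where the good parts live in frequency, which is the information needed to add up different scales.

\begin{proposition}\label{prop:dec}
Let $\chi\in C^\infty_c(\R\setminus\{0\})$ and let $\phi$ be a Schwartz function with $\psi\equiv0$. Then there are $k_0\geq1$ and Borel functions $w_k:\R^d\to[0,\infty)$, $k\geq k_0$, satisfying
\begin{equation}
\label{eq:overlap}
\sum_{j\in\Z}\sum_{k\geq k_0}w_k(\delta_j\xi)\leq C,\qquad\text{for a.e. }\xi\in\R^d,
\end{equation}
with the following property.

For every measure $\nu$ and every $\lambda>0$ there are a Borel set $\Omega\subset\R^d$ and splittings $\sigma_k*\phi*\nu=F_k+B_k$, $k\geq k_0$, such that $\widehat{F_k}=0$ on $\{w_k=0\}$ and
\begin{equation}
\label{eq:dec}
|\Omega|\leq\frac{C\|\nu\|}\lambda,\qquad\sum_k\|B_k\|_{L^1(\R^d\setminus\Omega)}\leq C\|\nu\|,\qquad\sum_k\int_{\{w_k>0\}}\frac{|\widehat{F_k}|^2}{w_k}\leq C\lambda\|\nu\|.
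\end{equation}
\end{proposition}
\begin{proof}
We begin with a bound on the multipliers. Put $\bar\xi:=(\xi_{d-1},\xi_d)$, pick $\zeta\in C^\infty_c(-2,2)$ with values in $[0,1]$ and equal to 1 on $[-1,1]$ and define $\Phi_k$ by
\[
\widehat{\Phi_k}(\xi):=\widehat\phi(\xi)\,\zeta(2^{-k/4}|\xi|)\big(1-\zeta(2^{k/4}|\bar\xi|)\big).
\]
We have
\begin{equation}
\label{eq:approx}
\|\phi-\Phi_k\|_{L^1}\leq C2^{-k/4}.
\end{equation}
Indeed, the first cut-off acts as convolution with an approximate identity at scale $2^{-k/4}$. The multiplier $\zeta(2^{k/4}|\bar\xi|)$ acts as convolution in $y$ with a kernel $K$ such that $\|\nabla K\|_{L^1(\R^2)}\leq C2^{-k/4}$. Since $\psi\equiv0$, it sends $\phi$ to $\int\phi(z,y')(K(y-y')-K(y))\,\d y'$, whose $L^1$ norm is at most $C2^{-k/4}$.

Let $\xi\in\supp\widehat{\Phi_k}$ and $\Lambda:=2^{k(d-1)}(|\xi_{d-1}|+2^k|\xi_d|)\geq2^{k(d-5/4)}$. The phase of the integral defining $\widehat{\sigma_k}(\xi)$ is
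\[
\xi\cdot\gamma(2^kt)=\Lambda P(t),\qquad\text{with}\qquad P(t)=at^{d-1}+bt^d+r(t),
\]
where $|a|+|b|=1$ and the polynomial $r$ has coefficients bounded by $2^{1-k/2}$. The Wronskian of $t^{d-2}$ and $t^{d-1}$ does not vanish for $t\neq0$. Hence, if $k_0$ is large enough, for $k\geq k_0$ we have $|P'|+|P''|\geq c$ on a fixed neighborhood of $\supp\chi$, and van der Corput's lemma gives $|\widehat{\sigma_k}(\xi)|\leq C\Lambda^{-1/2}$. Furthermore, if $A$ is a large constant and $\xi$ does not belong to
\[
S_k:=\big\{\xi\ :\ A^{-1}|\xi_{d-1}|\leq2^k|\xi_d|\leq A|\xi_{d-1}|\big\},
\]
then one of the two leading monomials dominates, $|P'|\geq c$ on $\supp\chi$, and integration by parts gives $|\widehat{\sigma_k}(\xi)|\leq C_M2^{-kM}$ for every $M$. Now define
\[
\begin{split}
w_k(\xi)&:=\frac{|\xi_{d-1}|}{1+\xi_{d-1}^2}\,\one_{S_k}(\xi)+2^{-k}\,\one_{\{2^{-k/4}\leq|\xi|\leq2^{1+k/4}\}},\\
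e_k(\xi)&:=\frac1{1+4^k\xi_d^2}\prod_{i<d}\frac1{1+\xi_i^2}.
\end{split}
\]
Let us check \eqref{eq:overlap} for $\xi_{d-1}\neq0$. For given $j$ we have $\delta_j\xi\in S_k$ for at most $C$ values of $k$, and the factor in front of $\one_{S_k}$, evaluated at $\delta_j\xi$, has bounded sum in $j$. For given $k$, the point $\delta_j\xi$ lies in the annulus for at most $k+2$ values of $j$. Thus \eqref{eq:overlap} holds. Moreover
\begin{equation}
\label{eq:mult}
|\widehat{\sigma_k}\widehat{\Phi_k}|^2\leq C2^{-k(d-1)}w_ke_k,\qquad\forall k\geq k_0.
\end{equation}
Outside $S_k$ this follows from the rapid decay just noticed, because $w_ke_k\geq c2^{-Ck}$ on $\supp\widehat{\Phi_k}$. As for $S_k$, observe that $\psi\equiv0$ means that $\widehat\phi$ vanishes on $\{\bar\xi=0\}$. Hence on $S_k$ we have $|\widehat\phi(\xi)|\leq C|\xi_{d-1}|(1+|\xi|)^{-d-1}$ and $e_k(\xi)\geq c(1+|\xi|)^{-2d}$, and it is sufficient to use the bound $|\widehat{\sigma_k}(\xi)|^2\leq C2^{-k(d-1)}/|\xi_{d-1}|$.

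We pass to the stopping time. Call \emph{column of order} $k\geq0$ the product of a half-open unit cube of the integer grid of $\R^{d-1}$ and of a half-open dyadic interval of length $2^k$. Two columns are either nested or disjoint. A column $R$ of order $k$ is \emph{heavy} if $|\nu|(R)>\lambda2^{kd}$. We \emph{select} the maximal heavy columns, and we say that a column is \emph{free} if it is not contained in a selected one. Denoting by $k(R)$ the order of $R$, we have
\begin{equation}
\label{eq:selected}
\sum_{R\text{ selected}}2^{k(R)d}\leq\frac{\|\nu\|}\lambda .
\end{equation}
Let $\nu_k$ be the restriction of $\nu$ to the union of the free columns of order $k$. The complement of this union is the union of the selected columns of order at least $k$, hence $\sigma_k*\phi*\nu=F_k+B_k$ with
\[
F_k:=\sigma_k*\Phi_k*\nu_k,\qquad B_k:=\sigma_k*(\phi-\Phi_k)*\nu_k+\sum_{\substack{R\text{ selected}\\ k(R)\geq k}}\sigma_k*\phi*(\one_R\nu).
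\]

For $R$ selected and $k_0\leq k\leq k(R)$ put $l:=k(R)-k$, $\varrho:=2^{l/(2d)}$ and let $\Omega_{R,k}$ be the closed $\varrho$-neighborhood of $R+\supp\sigma_k$. The support of $\sigma_k$ is covered by $C2^{k(d-1)}$ arcs $\gamma(I)$, with $I\subset[-C2^k,C2^k]$ an interval of length $2^{-k(d-2)}$. On each of these the first $d-1$ coordinates vary by at most $C$ and the last one by at most $C2^k$. Therefore
\[
|\Omega_{R,k}|\leq C2^{k(d-1)}\varrho^d2^{k(R)}=C2^{k(R)d}\,2^{-l(d-3/2)},
\]
and by \eqref{eq:selected} the set $\Omega:=\bigcup_{R,k}\Omega_{R,k}$ satisfies the first bound in \eqref{eq:dec}. The second one follows from \eqref{eq:approx} and
\[
\|\sigma_k*\phi*(\one_R\nu)\|_{L^1(\R^d\setminus\Omega)}\leq C|\nu|(R)\int_{\{|x|>\varrho\}}|\phi|\leq C2^{-l/(2d)}|\nu|(R).
\]

We are left with the third bound. The inverse Fourier transform of $e_k$ is a constant multiple of $2^{-k}\exp(-2^{-k}|x_d|-\sum_{i<d}|x_i|)$, so that \eqref{eq:mult} and Schur's test on the grid of columns of order $k$ give
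\[
\int_{\{w_k>0\}}\frac{|\widehat{F_k}|^2}{w_k}\leq C2^{-k(d-1)}\int e_k|\widehat{\nu_k}|^2\leq C\cE_k,\qquad\text{where}\quad\cE_k:=2^{-kd}\sum_{\substack{R\text{ free}\\k(R)=k}}|\nu|(R)^2 .
\]
Free columns are not heavy, hence $\cE_0\leq\lambda\|\nu\|$. For $k\geq1$, each half of a free column of order $k$ is either free or selected, and has mass at most $\lambda2^{kd}$. The inequality $(s+t)^2\leq2s^2+2t^2$ thus yields
\[
\cE_k\leq2^{1-d}\cE_{k-1}+2\lambda\sum_{\substack{R\text{ selected}\\k(R)=k-1}}|\nu|(R).
\]
Adding up we get $(1-2^{1-d})\sum_k\cE_k\leq3\lambda\|\nu\|$, and the proof is complete.
\end{proof}

\subsection{General formulation of the criterion}

We are ready for our main result.

\begin{theorem}[Cancellation criterion]\label{thm:main}
Let $d\geq3$, let $\phi$ be a Schwartz function on $\R^d$ and $\psi(z):=\int_{\R^2}\phi(z,y)\,\d y$.
\begin{itemize}
\item[i)] If $\psi\not\equiv0$, then for every $n$ large enough there is a compactly supported probability measure $\nu$ such that $f:=\phi*\nu$ satisfies
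\begin{equation}
\label{eq:lower}
\|\cH f\|_{1,\infty}\geq c\log n,\qquad\qquad\Big\|\max_{0\leq k\leq7n}|\sigma^{\chi_0}_k*f|\Big\|_{1,\infty}\geq c\log n .
\end{equation}
\item[ii)] If $\psi\equiv0$, then for every finite sum $f=\sum_j\phi_j*\nu_j$, the $\nu_j$'s being compactly supported complex measures, it holds
\begin{equation}
\label{eq:upper}
\|\cH f\|_{1,\infty}+\|\cM f\|_{1,\infty}\leq C\sum_j\|\nu_j\|.
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
We first deal with $(i)$. Let $g,\rho_s,E_s$ be as in Proposition \ref{prop:plane} and put
\[
D:=2^n,\qquad L:=D^2,\qquad T:=D^6,\qquad V:=LTD=D^9,\qquad G(u,v):=g\Big(\frac uL,\frac v{LT}\Big).
\]
By \eqref{eq:g} we have $|G|\leq C$, $|\nabla G|\leq C/L$, $\supp G\subset\{|v|\leq V\}$ and $\int G=L^2TD$. We work with the measure of density $G$ on the plane $\{z=0\}$ and normalize it only at the end, so that
\[
f(z,y)=\int_{\R^2}\phi(z,y')G(y-y')\,\d y'.
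\]
Fix a ball $Z\subset\R^{d-2}$ on which $|\psi|\geq c$. We shall look at points of the form
\begin{equation}
\label{eq:points}
x=\gamma(\tau)+(z,u,0),\qquad\text{with}\quad\tau=\frac{(d-1)T}{d\,s},\quad s\in[\tfrac1n,1],\quad z\in Z,\quad u\in\R,
\end{equation}
and we notice that $T/2\leq\tau\leq2^{7n}$. Given such a point, let $k$ be the integer with $2^k\leq\tau<2^{k+1}$. Then both $\cH f(x)$ and $\sigma_k^{\chi_0}*f(x)$ can be written as
\[
I:={\rm p.v.}\int f(x-\gamma(t))\,m(t)\,\frac{\d t}t,
\]
with $m\equiv1$ and $m(t)=2^{-k}t\,\chi_0(2^{-k}t)$ respectively. In either case $m(\tau)\geq c$, $|m(t)|+|tm'(t)|\leq C$ and, for $n$ large, $m$ is constant on $[-1,1]$. We claim that
\begin{equation}
\label{eq:claim}
\Big|d\,\tau^dI-LT\,m(\tau)\psi(z)\rho_s\Big(\frac uL\Big)\Big|\leq C\,\frac{LT}D .
\end{equation}

Put $J:=[\tau/2,2\tau]$. For $t\notin J$ the first coordinate of $x-\gamma(t)$ has modulus at least $\frac14\max\{\tau,|t|\}$. Since $d\geq3$, this is one of the $z$-coordinates, in which $f$ and $\nabla f$ decay faster than any power, uniformly in $n$. Using the bound on $\nabla f$ for the principal value on $[-1,1]$ and the one on $f$ elsewhere, we see that the contribution of $\R\setminus J$ to $d\,\tau^dI$ is at most $C$.

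On $J$ we use the variable $h:=\tau^d-t^d$, which is the last coordinate of $x-\gamma(t)$. The contribution of $J$ to $d\,\tau^dI$ becomes
\begin{equation}
\label{eq:J}
\int f(x-\gamma(t))\,m(t)\Big(\frac\tau t\Big)^d\,\d h .
\end{equation}
Write $f=\psi\otimes G+f_1$. The Lipschitz bound on $G$ gives $|f_1|\leq C/L$ everywhere, and the decay of $\phi$ gives $|f_1|\leq C|v|^{-2}$ for $|v|\geq2V$. Hence $f_1$ contributes to \eqref{eq:J} at most $C(V/L+1)\leq CLT/D$. For $\psi\otimes G$ only the values $|h|\leq V$ matter, and for $n$ large all of them correspond to some $t\in J$. For these values, the expansion of $t^i=\tau^i(1-h/\tau^d)^{i/d}$ shows that
\[
\begin{split}
|t/\tau-1|&\leq CV\tau^{-d}\leq CD^{-3},\\
|\tau^i-t^i|&\leq CV\tau^{i-d}\leq CD^{-3},\qquad i=1,\ldots,d-2,\\
|\tau^{d-1}-t^{d-1}-sh/T|&\leq CV^2\tau^{-d-1}\leq CD^{-3}.
\end{split}
\]
Thus, up to an error $CVD^{-3}=CLT/D^2$, the contribution of $\psi\otimes G$ to \eqref{eq:J} is
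\[
m(\tau)\psi(z)\int_\R G\Big(u+\frac{sh}T,h\Big)\,\d h=LT\,m(\tau)\psi(z)\rho_s\Big(\frac uL\Big),
\]
and \eqref{eq:claim} is proved.

Assume now that $u/L\in E_s$. Then $\rho_s(u/L)\geq\kappa s^{-d}\geq\kappa$, so for $n$ large the error in \eqref{eq:claim} is less than half of the main term. Since $s\tau\leq T$ we obtain
\[
|I|\geq c\,LT(s\tau)^{-d}\geq c\,LT^{1-d}.
\]
The map $(\tau,z,u)\mapsto x$ in \eqref{eq:points} is injective and has Jacobian $d\,\tau^{d-1}$. By \eqref{eq:plane}, the points just considered fill a set of measure at least
\[
c\,|Z|\,LT^d\int_{1/n}^1|E_s|s^{-d-1}\,\d s\geq c\,LT^dD\log n .
\]
Hence both quasi-norms in \eqref{eq:lower} are at least $cL^2TD\log n$. Dividing by $\int G=L^2TD$ we get $(i)$.

We turn to $(ii)$. Fix $\lambda>0$, put $\Sigma:=\sum_j\|\nu_j\|$ and let $\chi$ be either $\chi_0$ or $\chi_1$. For each $j$ we apply Proposition \ref{prop:dec} to the image of $\nu_j$ under $\delta_{-j}$, with $2^{jQ}\lambda$ in place of $\lambda$, and then we scale back. Taking the union of the exceptional sets, we obtain a set $\Omega$ and splittings $\sigma_{j+k}*\phi_j*\nu_j=F_{j,k}+B_{j,k}$, $k\geq k_0$, such that
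\begin{equation}
\label{eq:all}
|\Omega|\leq\frac{C\Sigma}\lambda,\qquad\sum_{j,k}\|B_{j,k}\|_{L^1(\R^d\setminus\Omega)}\leq C\Sigma,\qquad\int\Big(\sum_{j,k}|\widehat{F_{j,k}}|\Big)^2\leq C\lambda\Sigma.
\end{equation}
For the last bound we used the Cauchy-Schwarz inequality with weights $w_k\circ\delta_j$ together with \eqref{eq:overlap}.

As for the indices $k<k_0$, we have $|\sigma_k*\phi(x)|\leq C(1+|x|)^{-d-1}$, with an additional factor $2^k$ on the right if $\chi=\chi_1$, because $\int\chi_1=0$. Hence the function
\[
N:=\sum_j\sup_{k<k_0}|\sigma_{j+k}*\phi_j*\nu_j|\quad\text{if }\chi=\chi_0,\qquad N:=\sum_j\sum_{k<k_0}|\sigma_{j+k}*\phi_j*\nu_j|\quad\text{if }\chi=\chi_1,
\]
satisfies $\|N\|_{L^1}\leq C\Sigma$. In the two cases we have respectively, a.e.\ outside $\Omega$,
\[
\begin{split}
\cM f&\leq N+\sum_{j,k}|B_{j,k}|+\Big(\sum_{l\in\Z}\Big|\sum_{j+k=l}F_{j,k}\Big|^2\Big)^{1/2},\\
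|\cH f|&\leq N+\sum_{j,k}|B_{j,k}|+\Big|\sum_{j,k}F_{j,k}\Big|.
\end{split}
\]
By Plancherel's theorem and \eqref{eq:all}, the last term in each line has squared $L^2$ norm at most $C\lambda\Sigma$. Chebyshev's inequality then shows that the sets $\{\cM f>\lambda\}$ and $\{|\cH f|>\lambda\}$ have measure at most $C\Sigma/\lambda$, which is \eqref{eq:upper}.
\end{proof}

\section{Applications}

\subsection{The Hardy space estimate}

Recall that an \emph{atom} is a function with integral 0, supported in a translate of a box $\prod_{i=1}^d[-r^i,r^i]$, $r>0$, and bounded by the reciprocal of its volume. The space $H^1$ consists of the sums $\sum_i\lambda_ia_i$, where the $a_i$'s are atoms and $\sum_i|\lambda_i|<\infty$, and its norm is the infimum of $\sum_i|\lambda_i|$ among all such representations. This norm is translation invariant, dominates the one of $L^1$ and scales like it under $\delta_j$.

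\begin{theorem}[Failure of the Hardy space estimate]\label{thm:hardy}
Let $d\geq3$. Then for every $n$ large enough there is $f_n\in C^\infty_c(\R^d)$ which satisfies \eqref{eq:lower} and $\|f_n\|_{H^1}\leq C$. In particular, neither $\cH$ nor $\cM$ is bounded from $H^1$ to $L^{1,\infty}$.
\end{theorem}
\begin{proof}
Take a non-zero $\psi\in C^\infty_c(\R^{d-2})$ with $\int\psi=0$, put $\phi:=\psi\otimes\omega$ and let $f_n:=\phi*\nu$ be given by point $(i)$ of Theorem \ref{thm:main}. For every half-open cube $R$ of the integer grid of $\R^d$, the function $\phi*(\one_R\nu)$ has integral 0, is bounded by $C\nu(R)$ and is supported in a set of diameter at most $C$. Hence it is $C\nu(R)$ times an atom, and the conclusion follows adding up over $R$.
\end{proof}

A few observations are in order:
\begin{itemize}
\item[i)] All the atoms in this proof have unit size, so the choice of the dilations plays no role. The same functions are bounded in the classical isotropic Hardy space, for which the estimate is thus false as well.

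\item[ii)] Higher order cancellation does not help. One can take $\phi$ with $\widehat\phi$ supported in an arbitrarily small ball centered at $(1,0,\ldots,0)$ and not vanishing at this point. Then all the moments of $\phi*\nu$ vanish, and these functions stay bounded even in the homogeneous Besov space $\dot B^0_{1,1}$.

\item[iii)] Point $(ii)$ of Theorem \ref{thm:main} provides a substitute for \eqref{eq:christ} in higher dimensions, but only for smooth atoms, whose regularity enters in \eqref{eq:approx} and \eqref{eq:mult}. We do not know whether it remains true for atoms which satisfy \eqref{eq:cancel} and are merely bounded.
\end{itemize}

\subsection{Almost everywhere divergence}

For $f\in L^1(\R^d)$ the averages
\[
A_rf(x):=\frac1r\int_0^rf(x-\gamma(t))\,\d t
\]
are defined for all $r>0$ at a.e.\ $x$. If $f\in L^p$ for some $p>1$, they converge a.e.\ to $f$ as $r\downarrow0$, see \cite{SteinWainger78}. To show that this fails on $H^1$ we combine Theorem \ref{thm:hardy} with the randomization argument of Stein \cite{Stein61}. We shall use the following lemma of Calder\'on, for which see Section 2 of Chapter X in \cite{Stein93}: if the measurable sets $Z_i$ lie in a fixed cube and $\sum_i|Z_i|=\infty$, then there are $x_i\in\R^d$ such that almost every point of $\R^d$ belongs to infinitely many of the sets $x_i+Z_i$.

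\begin{theorem}[Divergence of the averages on $H^1$]\label{thm:div}
Let $d\geq3$. Then there exists $f\in H^1$ such that
\[
\limsup_{r\downarrow0}|A_rf(x)|=+\infty,\qquad\text{for a.e. }x\in\R^d.
\]
\end{theorem}
\begin{proof}
In this proof $\sigma_k=\sigma_k^{\chi_0}$. An integration by parts gives
\begin{equation}
\label{eq:parts}
\sigma_k*f(x)=-\int t\chi_0'(t)\,A_{2^kt}f(x)\,\d t,
\end{equation}
so it is enough to find $f\in H^1$ with $\limsup_{k\to-\infty}|\sigma_k*f|=+\infty$ a.e.

Given an integer $m\geq1$, take $f_n$ as in Theorem \ref{thm:hardy} with $n$ large. Multiplying it by a constant we get a function $h\in C^\infty_c(\R^d)$ and a bounded set $Z$ of positive measure such that
\[
\|h\|_{H^1}\leq2^{-m}|Z|,\qquad\qquad\max_{0\leq k\leq7n}|\sigma_k*h|>m\quad\text{on }Z.
\]
Replace $h$ with $h\circ\delta_j$ and $Z$ with $\delta_{-j}Z$, for $j$ large. The first inequality is unchanged, $Z$ is now contained in $[-\frac12,\frac12]^d$, and the maximum runs over indices $k\leq-m$.

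We list the pairs $(h,Z)$ so obtained for $m=1,2,\ldots$, repeating each of them $\lceil1/|Z|\rceil$ times. This produces a sequence $(h_i,Z_i)$, with corresponding integers $m_i\to\infty$, such that $\sum_i\|h_i\|_{H^1}<\infty$ and $\sum_i|Z_i|=\infty$. Let $x_i$ be given by Calder\'on's lemma and
\[
f:=\sum_i\eps_i\,h_i(\cdot-x_i)\in H^1,
\]
where the $\eps_i$'s are independent symmetric random signs.

Almost every $x$ lies in infinitely many of the sets $x_i+Z_i$ and satisfies $\sum_i\sigma_k*|h_i|(x-x_i)<\infty$ for all $k$. Fix such an $x$. Whenever $x\in x_i+Z_i$, there is $k\leq-m_i$ such that flipping $\eps_i$ changes $\sigma_k*f(x)$ by more than $2m_i$, and thus $|\sigma_k*f(x)|>m_i$ with probability at least $\frac12$. It follows that the event $\limsup_{k\to-\infty}|\sigma_k*f(x)|=+\infty$ has probability at least $\frac12$. Each $h_i$ being bounded, this is a tail event, so that its probability is 1. By Fubini's theorem almost every choice of the signs gives the desired function.
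\end{proof}

\begin{remark}{\rm
Identity \eqref{eq:parts} also shows that $\cM f\leq C\sup_{r>0}|A_rf|$. Hence Theorem \ref{thm:hardy} applies to the maximal function with sharp cut-offs, the absolute value being taken outside the integral.
}\fr\end{remark}

\subsection{The case of functions with compact spectrum}

Condition \eqref{eq:cancel} says that $\widehat\phi$ vanishes on the subspace
\[
\Pi:=\{\xi\in\R^d\ :\ \xi_{d-1}=\xi_d=0\}.
\]
We close by noticing that $\Pi$ is exactly the set of frequencies near which the weak type $(1,1)$ inequality breaks down.

\begin{theorem}[Location of the obstruction]\label{thm:spec}
Let $d\geq3$, let $K\subset\R^d$ be compact and let $\mathcal T$ be either $\cH$ or $\cM$. Consider the inequality
\begin{equation}
\label{eq:spec}
\|\mathcal Tf\|_{1,\infty}\leq C_K\|f\|_{L^1},\qquad\text{for all Schwartz functions $f$ with }\supp\widehat f\subset K.
\end{equation}
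If $K\cap\Pi=\emptyset$, then \eqref{eq:spec} holds for some $C_K<\infty$. If the interior of $K$ meets $\Pi$, then it holds for no $C_K<\infty$.
\end{theorem}
\begin{proof}
In the first case pick $\phi$ with $\widehat\phi\in C^\infty_c(\R^d\setminus\Pi)$ equal to 1 on $K$. Then $f=\phi*f$ is the limit in the Schwartz topology of $f_r:=\phi*(f\one_{\{|x|\leq r\}})$ as $r\to\infty$, so that $\mathcal Tf_r\to\mathcal Tf$ pointwise. Point $(ii)$ of Theorem \ref{thm:main} and Fatou's lemma give \eqref{eq:spec}.

In the second case pick $\phi$ with $\widehat\phi$ smooth, supported in $K$ and not identically zero on $\Pi$. Then $\psi\not\equiv0$, and the functions $\phi*\nu$ in point $(i)$ of Theorem \ref{thm:main} have spectrum in $K$ and $L^1$ norm at most $\|\phi\|_{L^1}$. Thus \eqref{eq:lower} rules out \eqref{eq:spec}.
\end{proof}

\end{document}
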